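\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\ft}{\ensuremath{FT_d^h(k)}}
\newcommand{\bt}{\ensuremath{BT_d^h(k)}}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\Digit}{\textsc{Digit}}
\newcommand{\Push}{\textsc{Push}}
\newcommand{\Pop}{\textsc{Pop}}
\newcommand{\acc}{\mathit{acc}}

\title{Induced Matchings and Branching Programs\\ for Tree Evaluation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the tree evaluation problem can be solved by an unambiguous
nondeterministic machine in polynomial time and space
$O(\log n\sqrt{\log\log n})$. The best earlier space bound known to us, with or
without nondeterminism, is $O(\log n\log\log n/\log\log\log n)$, and it takes
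superpolynomial time. Our algorithm is \emph{thrifty}: in a successful run, each
node function is queried only at the true values of the children. For binary
trees of fixed height $h$ with values in $[k]$, we show that the smallest
nondeterministic thrifty branching programs have $k^{4-2^{-\Theta(h)}}$ states.
Thus the fractional pebbling bound $k^{h/2+1}$, which Cook, McKenzie, Wehr,
Braverman and Santhanam proved optimal for $h\le4$, is not optimal in general.
We also determine the size of unrestricted binary branching programs for every
fixed degree and every fixed height $h\ge3$. It is $n^{2+o(1)}$ for deterministic
programs and $n^{3/2+o(1)}$ for nondeterministic ones.
\end{abstract}

\tableofcontents

\section{Introduction}

None of the inclusions
\[
 \mathbf{L}\subseteq\mathbf{UL}\subseteq\mathbf{NL}\subseteq
 \mathbf{LogCFL}\subseteq\mathbf{P}
\]
is known to be proper. Cook, McKenzie, Wehr, Braverman and Santhanam
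\cite{CMWBS} put forward the \emph{tree evaluation problem} as a way to separate
$\mathbf{NL}$ from $\mathbf{LogCFL}$. An instance is a complete $d$-ary tree with
$h$ levels, with an element of $[k]$ at each leaf and the table of a function
$f_i:[k]^d\to[k]$ at each other node $i$. Values propagate upward. The problem
\ft\ asks for the value of the root, and \bt\ asks whether that value is $1$.
We write $n$ for the input length and $\ell$ for $\lceil\log k\rceil$.

The algorithms in \cite{CMWBS} come from pebbling and use space $\Theta(h\ell)$,
which can be $\Theta(\log^2 n)$. They are \emph{thrifty}, meaning that $f_i$ is
consulted only at the true values of the children of $i$. For $d=2$ it is shown
there that deterministic thrifty branching programs (BPs) need $k^h$ states.
Nondeterministic ones can make do with $O(k^{h/2+1})$ states, and this is proved
optimal for $h\le4$. The extension to all heights is left open.

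Cook and Mertz \cite{CM24} later reduced the space to $O(\log n\log\log n)$, and
Stoeckl and Goldreich \cite{Gol2} saved a further factor of $\log\log\log n$.
These algorithms are deterministic, run in superpolynomial time, and read whole
function tables. Our main result is that nondeterminism permits less space,
polynomial time and thriftiness all at once.

\begin{theorem}[Main theorem]\label{t:main}
Fix $d\ge2$, and let $S=h+\ell+\sqrt{h\ell\log\ell}$. With $h$ and $k$ part of
the input, \ft\ is solved by an unambiguous Turing machine in polynomial time
and space
\[
 O(S)\subseteq O\bigl(\log n\sqrt{\log\log n}\bigr).
\]
It is also solved by nondeterministic thrifty BPs with $2^{O(S)}$ states.
\end{theorem}

The idea is to guess the value of a child and to verify the guess in memory that
is already in use. Let $c$ be the true value and $c'$ the guess, both written as
integer vectors, and let a register hold an arbitrary vector $x$. We evaluate
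the child and add $c$ to the register. We then guess $c'$, use it, and subtract
it twice. Finally we evaluate the child again and add $c$. With $e=c-c'$, the
register has passed through $x$, $x+e$ and $x+2e$. If these three points have
the same norm then $e=0$, so the guess was right and the register is restored.
Hence each level of the recursion needs to remember only a norm. If values are
suitably encoded, a coarse approximation of the norm is enough.

\subsection{Summary of Contributions}

\begin{itemize}
\item We prove Theorem~\ref{t:main}. The proof turns any graph with many large
induced matchings into an algorithm. If there are graphs with polynomially many
disjoint induced matchings of linear size, which is a well-known open question,
then tree evaluation is in $\mathbf{NL}/\mathrm{poly}$ (Corollary~\ref{c:RS}).

\item For fixed $d\ge2$ and $h\ge3$ we show that the smallest unrestricted binary
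BPs for \ft\ and \bt\ have
\begin{align*}
 & k^{2d+o(1)}=n^{2+o(1)} &&\text{states in the deterministic case,}\\
 & k^{3d/2+o(1)}=n^{3/2+o(1)} &&\text{states in the nondeterministic case}
\end{align*}
(Corollary~\ref{c:tight}). So the Ne\v{c}iporuk bounds of \cite{CMWBS} have the
right exponent at every height.

\item For fixed $d$ and large fixed $h$ we prove upper and lower bounds of the
form $k^{2d-2^{-\Theta(h)}}$ for nondeterministic thrifty BPs solving \bt\
(Theorems~\ref{t:upper} and~\ref{t:lower}). For $d=2$ the upper bound beats
fractional pebbling whenever $h\ge6$. Thrifty BPs also turn out not to be optimal
among nondeterministic BPs (Corollary~\ref{c:TH}).
\end{itemize}

We do not show that the problem is in $\mathbf{NL}$, and we do not improve the
deterministic space bound for unbounded height.

\subsection{Relation to previous work}

Computing in memory that is already full is the subject of catalytic computation
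\cite{BCKLS}, which Cook and Mertz \cite{CM20,CM24} applied to tree evaluation.
Henzinger, Pyne and Ragavan \cite{HPR} use matching vectors to obtain
deterministic polynomial time with $O(\log n)$ free space, at the price of
$2^{O(\log^\varepsilon n)}$ catalytic space. Their reduction to a combinatorial
object is similar in spirit to our Section~\ref{s:connect}. A claimed
deterministic algorithm with polynomial time and space $O(\log^{1+\varepsilon}n)$
has been withdrawn \cite{AC}. Our deterministic fixed-height bound is the
Cook--Mertz procedure, in Goldreich's formulation \cite{Gol1}, arranged so as to
minimize the exponent.

The equality test sketched above has a long history. The use of spheres to avoid
progressions is due to Behrend \cite{Beh}, the link with induced matchings to
Ruzsa and Szemer\'edi \cite{RS}, and the use of such colourings in communication
protocols to Chandra, Furst and Lipton \cite{CFL}. The construction in
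Section~\ref{s:checkers} is a variant of that of Fischer et al.\ \cite{FLN}.
Closest to our work, Pyne, Sheffield and Wang \cite{PSW} connect
Ruzsa--Szemer\'edi graphs with catalytic communication protocols for equality.
Our \emph{checkers} are essentially three-round protocols of this kind, and we
do not claim them as new. What is new is their recursive use to verify guesses.
The party who speaks twice is played by two evaluations of a subtree, and the
party who speaks once is played by a guess that is never stored across a
recursive call.

Vanderzwet \cite{Van} proved that the fractional pebbling number of the binary
tree is exactly $h/2+1$. Lower bounds of $k^{\Omega(h)}$ are known for
nondeterministic BPs that are thrifty and satisfy an independence or read-once
condition \cite{KS,Liu}, and for semantic read-once BPs \cite{EMP}.
Theorem~\ref{t:main} shows that thriftiness alone does not give such a bound.
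With no extra condition, the best thrifty lower bound known to us for $d=2$ was
the $\Omega(k^3)$ of \cite{CMWBS}. Our lower bound starts from the cut-and-paste
argument used there. Entropy arguments were applied to thrifty programs in
\cite{KS}.

\subsection{Organization}

Section~\ref{s:prelim} fixes the models and defines checkers.
Section~\ref{s:connect} turns a checker into a tree evaluation algorithm.
Section~\ref{s:checkers} constructs checkers and proves Theorem~\ref{t:main}.
Section~\ref{s:BP} contains the upper and lower bounds for fixed height.

\section{Preliminaries}\label{s:prelim}

Logarithms are to base $2$, and $|x|$ is the Euclidean norm of a vector $x$.
Leaves have height $1$. The root is node $1$ and has height $h$ and depth $0$.
The value of node $i$ is $v_i$. We assume $d,h,k\ge2$, and $d$ is always fixed.
Since $n=\Theta(d^hk^d\log k)$, we have $\log n=\Theta(h+\ell)$.

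\subsection{Branching programs}

We use the model of \cite{CMWBS}. The variables are the leaf labels and the
table entries. A \emph{nondeterministic $k$-way BP} is a directed multigraph
with a start state and one final state for each output. Every other state
queries a variable, and its outgoing edges carry labels from $[k]$. A
\emph{computation} is a walk from the start state along edges whose labels agree
with the input. On each input some computation must reach a final state, and
every computation that does so must give the right output. The BP is
\emph{deterministic} if each nonfinal state has exactly one edge with each label.
A \emph{binary} BP queries single bits, where $c\in[k]$ is encoded by the $\ell$
bits of $c-1$. The size of a BP is its number of states.

\begin{defn}[\cite{CMWBS}]
A $k$-way BP is \emph{thrifty} if, on every input and in every computation that
reaches a final state, each query $f_i(\vec c\,)$ has $\vec c$ equal to the tuple
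of values of the children of $i$.
\end{defn}

We describe BPs by procedures that may guess and abort. The states are the
memory configurations that occur on some input, with halting configurations
merged according to their output. A step that does not need the input makes a
dummy query to a leaf. In the deterministic case, edges used by no input are
directed arbitrarily. A procedure or machine solves a problem
\emph{unambiguously} if on each input exactly one run does not abort, and that
run gives the right output.

\subsection{Checkers}

\begin{defn}
A \emph{$(k,K)$-checker} on a finite set $X$ is a family of injections
$\lambda_c,\rho_c:X\to X\times[K]$, for $c\in[k]$, such that
\begin{equation}\label{e:check}
 \lambda_c(x)=\lambda_{c'}(x')\ \text{ and }\ \rho_{c'}(x')=\rho_c(x'')
 \quad\Longrightarrow\quad c=c'.
\end{equation}
\end{defn}

By injectivity, the two equations then also force $x=x'=x''$.

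A matching in a graph is \emph{induced} if no other edge of the graph joins two
of its vertices.

\begin{lemma}\label{l:RS}
If a graph with at most $KN$ vertices has $k$ edge-disjoint induced matchings of
$N$ edges each, then there is a $(k,K)$-checker on $[N]$.
\end{lemma}

\begin{proof}
Regard the vertices as elements of $[N]\times[K]$, and let
$\lambda_c(x),\rho_c(x)$ be the two ends of the $x$th edge of the $c$th matching.
The equations in (\ref{e:check}) say that an edge of matching $c'$ joins two
vertices of matching $c$. That edge then belongs to matching $c$, so $c=c'$.
\end{proof}

\section{Connecting Checkers and Tree Evaluation}\label{s:connect}

\begin{theorem}\label{t:sim}
Given a $(k,K)$-checker on $X$, the problem \ft\ is solved unambiguously by a
thrifty procedure that makes at most $(2d)^h$ recursive calls and has
\[
 (k|X|)^{O(1)}\,(2K)^{O(h)}
\]
configurations. The implied constants depend only on $d$.
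\end{theorem}

\begin{proof}
The global memory consists of an output register and two \emph{banks}, each with
$d$ registers that hold elements of $X$. A call at a node of depth $j$
\emph{owns} bank $j\bmod2$, whose registers it names $x_1,\dots,x_d$. It also has
$d$ local \emph{tags} $t_1,\dots,t_d\in[K]$, initially $1$.

A call does not return a value. Instead its caller gives it an \emph{action} to
perform with that value. There are three kinds of action. The first two refer
to the bank and tags of the call that issues them.
\begin{itemize}
\item $\Push_s(c)$: set $(x_s,t_s):=\lambda_c(x_s)$.
\item $\Pop_s(c)$: abort unless $(x_s,t_s)=\rho_c(x)$ for some $x$, and set
$x_s:=x$.
\item $\textsc{Out}(c)$: write $c$ in the output register.
\end{itemize}
If $i$ is a leaf, the procedure $\Eval(i,\alpha)$ queries its label $c$ and
performs $\alpha(c)$. If $i$ has children $i_1,\dots,i_d$, it does the following.
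\begin{enumerate}
\item For $s=1,\dots,d$, call $\Eval(i_s,\Push_s)$.
\item Guess $c'_1,\dots,c'_d\in[k]$. For each $s$, abort unless
$(x_s,t_s)=\lambda_{c'_s}(x')$ for some $x'$, and set
$(x_s,t_s):=\rho_{c'_s}(x')$. Query $c=f_i(c'_1,\dots,c'_d)$ and perform
$\alpha(c)$. Then erase $c$ and the guesses.
\item For $s=1,\dots,d$, call $\Eval(i_s,\Pop_s)$.
\end{enumerate}

\noindent\textbf{Claim.} Let the memory have arbitrary initial contents. If
$\alpha(v_i)$ aborts on these contents, then every run of $\Eval(i,\alpha)$
aborts. Otherwise exactly one run does not abort. That run is thrifty, and its
net effect on the memory is that of $\alpha(v_i)$.

\medskip
We use induction on the height of $i$, the case of a leaf being immediate. Let
$c_s=v_{i_s}$. By induction we may replace the calls in steps 1 and 3 by the
actions $\Push_s(c_s)$ and $\Pop_s(c_s)$. These actions and the updates of
$(x_s,t_s)$ in step 2 touch only the bank and tags of the present call. The
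action $\alpha$ touches only the other bank and the caller's tags, or the output
register. So $\alpha$ is applied to the initial contents of its data, and it
does not interfere with the tests of the present call.

Suppose $x_s$ initially holds $x$. The tests on $(x_s,t_s)$ in steps 2 and 3 both
succeed exactly when there are $x',x''$ with
\[
 \lambda_{c_s}(x)=\lambda_{c'_s}(x'),\qquad \rho_{c'_s}(x')=\rho_{c_s}(x'').
\]
By (\ref{e:check}) this happens if and only if $c'_s=c_s$, and then $x_s$ ends
with $x''=x$. So only the correct tuple of guesses survives. For that tuple the
query is thrifty, its answer is $v_i$, and the bank is restored. This proves the
Claim.

We run $\Eval(1,\textsc{Out})$ from any fixed initial contents. Each call makes
at most $2d$ further calls. A configuration consists of the $2d$ registers, the
output register, at most $d+1$ elements of $[k]$ for step 2 of the innermost
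call, and a stack of at most $h$ frames. A frame holds $d$ tags and one of $O(1)$
program positions. The program positions determine the node and the action of
every active call. The stated bounds follow.
\end{proof}

\begin{cor}\label{c:RS}
Suppose there are constants $K,C$ such that for every $k\ge2$ there are
$N\le k^C$ and a graph on at most $KN$ vertices with $k$ edge-disjoint induced
matchings of $N$ edges each. Then \ft\ has nondeterministic thrifty BPs of size
$n^{O(1)}$. In particular \bt, with $h$ and $k$ part of the input, is in
$\mathbf{NL}/\mathrm{poly}$.
\end{cor}

\begin{proof}
Combine Lemma~\ref{l:RS} with Theorem~\ref{t:sim}.
\end{proof}

For constant $K$, the construction of \cite{FLN} gives $N=k^{O(\log\log k)}$.

\section{Checker Bounds}\label{s:checkers}

The registers in Theorem~\ref{t:sim} are paid for once, while the tags are paid
for at every level. We therefore want to trade one cost against the other.

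\begin{lemma}\label{l:checker}
For each integer $a$ with $1\le a\le\ell$ there is a $(k,16\cdot4^a)$-checker on
a set $X$ with
\[
 \log|X|=O\Bigl(\ell+\frac{\ell\log(2\ell)}{a}\Bigr).
\]
A description of $O(\ell)$ bits can be found in time $2^{O(\ell)}$ and space
$O(\ell)$. Given this description, the maps $\lambda_c,\rho_c$ can be evaluated
and inverted, and membership in their images decided, in time $\ell^{O(1)}$ and
space $O(\ell+\log|X|)$.
\end{lemma}

\begin{proof}
Let $m=\lceil8\ell/a\rceil$, so that $8\ell\le am\le9\ell$. We first need a code,
which we get by a standard argument. Choose $am+\ell-1$ random bits $r_j$, and
let $A$ be the $am\times\ell$ matrix over $\mathbb F_2$ with $A_{ij}=r_{i+j-1}$.
For $y\ne0$ the vector $Ay$ is uniformly distributed, since each successive
coordinate involves a new bit $r_j$. By Hoeffding's inequality its weight is at
most $am/4$ with probability at most $\exp(-am/8)<2^{-\ell}$. Hence some $A$
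gives weight greater than $am/4$ for all $y\ne0$. Exhaustive search finds one
within the stated bounds.

For $c\in[k]$, apply $A$ to the bits of $c-1$ and cut the result into $m$ blocks
of $a$ bits. This gives an integer vector $u_c\in\{0,\dots,2^a-1\}^m$. Two
different such vectors differ in more than $m/4$ coordinates, so
\begin{equation}\label{e:dist}
 m/4<|u_c-u_{c'}|^2\le m4^a\qquad(c\ne c').
\end{equation}

Let $q=4m4^a$ and $X=\mathbb Z_q^m$. Then $\log|X|=m\log q$ is as claimed. For
$x\in X$ let $\varphi(x)\in\{0,\dots,q-1\}$ be the residue of $\sum_jx_j^2$
modulo $q$. Define
\[
 \chi(x)=1+\lfloor4\varphi(x)/m\rfloor\in[16\cdot4^a],\qquad
 \lambda_c(x)=(x+u_c,\chi(x)),\qquad \rho_c(x)=(x-u_c,\chi(x)).
\]
These maps are injective. A pair $(y,t)$ is in the image of $\lambda_c$ exactly
when $\chi(y-u_c)=t$, and similarly for $\rho_c$. This gives the claims about
time and space.

Suppose the two equations in (\ref{e:check}) hold with $c\ne c'$, and let
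$e=u_c-u_{c'}\in\mathbb Z^m$. Then $x'=x+e$ and $x''=x+2e$ in $X$, and
$\chi(x)=\chi(x')=\chi(x'')$. So the integer
\[
 \delta=\varphi(x)-2\varphi(x')+\varphi(x'')
\]
has absolute value less than $m/2$. Expanding the squares gives
$\delta\equiv2|e|^2\pmod q$. But $m/2<2|e|^2\le q/2$ by (\ref{e:dist}), so
$0<2|e|^2-\delta<q$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Use the checker of Lemma~\ref{l:checker} in Theorem~\ref{t:sim}, with
\[
 a=\min\Bigl\{\ell,\ \Bigl\lceil\sqrt{\ell\log(2\ell)/h}\,\Bigr\rceil\Bigr\}.
\]
A configuration takes $O(\ell+\ell\log(2\ell)/a+ha)=O(S)$ bits, which gives the
BP. A Turing machine needs a further $O(\log n)=O(S)$ bits to locate input
entries. It makes at most $(2d)^h\le d^{2h}=O(n^2)$ calls. The work within each
call and the initial search for $A$ take polynomial time. Finally, $h$ and
$\ell$ are $O(\log n)$, so $S=O(\log n\sqrt{\log\log n})$.
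\end{proof}

The space is $O(\log n)$ whenever $\ell=O(h/\log h)$ or $h=O(\ell/\log\ell)$.
On such instances \bt\ is therefore in $\mathbf{UL}\cap\mathbf{coUL}$. The second
range was already known to be in $\mathbf L$ \cite{Gol1}.

\section{Branching Program Bounds}\label{s:BP}

From now on $h$ is fixed as well as $d$, and we ask for the exponent of $k$.

\subsection{Upper bounds}

\begin{theorem}[BP upper bounds]\label{t:upper}
Fix $d,h\ge2$ and $\varepsilon>0$.
\begin{enumerate}
\item[(a)] \ft\ has deterministic BPs with $O(k^{2d+\varepsilon})$ states.
\item[(b)] \ft\ has nondeterministic BPs with $O(k^{3d/2+\varepsilon})$ states.
\item[(c)] \bt\ has nondeterministic thrifty BPs with
$O(k^{2d-d2^{2-h}+\varepsilon})$ states.
\end{enumerate}
Parts (a) and (b) hold for binary BPs as well as for $k$-way BPs.
\end{theorem}

For (b) we handle half of the arguments of $f_i$ by Cook--Mertz interpolation and
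guess the other half. The saving comes from using one register for both jobs.

\begin{proof}
Fix a multiple $m$ of $2^h$ with $5h/m\le\varepsilon$. Constants below may
depend on $d,h,m$. Let $D=2^{\lceil\ell/m\rceil}=O(k^{1/m})$ and
$\Delta=\{0,\dots,D-1\}$. Represent $c\in[k]$ by the $m$ base-$D$ digits of $c-1$.
The values of the children of a node then form a vector of $M=dm$ digits.

\medskip\noindent\textbf{Parts (a) and (b).}
Let $M=M_1+M_2$, and split this vector as
$(y,b)\in\Delta^{M_1}\times\Delta^{M_2}$. There is one global register
$z\in\mathbb Z^R$, where $R=\max(M_1,M_2)$. Shorter vectors are padded with zeros
when added to $z$. Let $p$ be a prime with $MD<p\le2MD$.

We define a procedure $\Digit(i,t)$ that returns digit $t$ of $v_i$ and restores
$z$. At a leaf it reads the digit. For an internal node, let $g(x,b')$ be digit
$t$ of the entry of $f_i$ indexed by $(x,b')\in\Delta^{M_1}\times\Delta^{M_2}$.
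If $(x,b')$ does not encode a tuple in $[k]^d$, let $g(x,b')=0$ and make no
query. For $j\in\Delta$ let $L_j$ be the polynomial of degree $D-1$ over
$\mathbb F_p$ that is $1$ at $j$ and $0$ on the rest of $\Delta$. Put
\[
 F_{b'}(w)=\sum_{x\in\Delta^{M_1}}g(x,b')\prod_{s=1}^{M_1}L_{x_s}(w_s).
\]
This polynomial has total degree at most $M_1(D-1)\le p-2$, and
$F_b(y)=g(y,b)$ is the digit we want.

Any one coordinate of $y$ or $b$ can be fetched by a recursive call. In steps 1,
2, 4 and 5 below, the coordinates are fetched, used and erased one at a time.
Set $\acc:=0\in\mathbb F_p$, and for $\mu=1,\dots,p-1$ do the following.
\begin{enumerate}
\item Add the vector $(\mu y\bmod p)$ to $z$.
\item Record $\nu:=|z|^2$. Add $b$ to $z$.
\item Guess $b'\in\Delta^{M_2}$ and subtract it from $z$. Abort unless
$|z|^2=\nu$. Subtract $F_{b'}(\mu^{-1}z\bmod p)$ from $\acc$, evaluating the sum
over $x$ term by term. Subtract $b'$ from $z$ again, and erase $b'$.
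\item Add $b$ to $z$. Abort unless $|z|^2=\nu$.
\item Subtract $(\mu y\bmod p)$ from $z$.
\end{enumerate}
Then return $\acc$.

We show by induction on the height that, for every initial value $\tau$ of $z$,
exactly one run does not abort, and that it returns the right digit and restores
$z$. Consider a round that starts with $z=\tau$. Let $z_0$ be the register after
step 1, and let $e=b-b'$. The two tests say that $|z_0+e|^2$ and $|z_0+2e|^2$
both equal $|z_0|^2$. Since
\begin{equation}\label{e:par}
 |z_0|^2-2|z_0+e|^2+|z_0+2e|^2=2|e|^2,
\end{equation}
they both succeed if and only if $b'=b$. In that case the round restores $z$ and
subtracts $G(\mu^{-1})$ from $\acc$, where $G(\xi)=F_b(y+\xi\tau)$. We have
$\deg G\le p-2$, and $\sum_{\xi\ne0}\xi^j=0$ in $\mathbb F_p$ for $1\le j\le p-2$.
Hence $\sum_{\xi\ne0}G(\xi)=-G(0)$, and the procedure returns $G(0)=g(y,b)$.

The main program starts with $z=0$. For $t=1,\dots,m$ it calls $\Digit(1,t)$ and
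stores the result in $z_t$, which is possible because $R\ge M/2\ge m$. It then
outputs the value whose digits it has stored.

It remains to count configurations. In any run, each active call has displaced
each coordinate of $z$ by at most $p+2D$. So all coordinates are $O(D)$ in
absolute value, and $z$ has $O(D^R)$ possible values. A frame holds $\mu$, $\acc$
and one digit, each with $O(D)$ possible values. It also holds $\nu=O(D^2)$ and
some indices of constant range. The stack thus has $O(D^{5h})$ configurations.
Only the innermost call holds a pair $(x,b')$, and there are $D^M$ such pairs.
The total is
\[
 O(D^{M+R+5h})=O(k^{d+R/m+\varepsilon}).
\]
Each query needs only one digit of an input entry. A binary BP can read that
digit bit by bit in the space already counted.

With $M_2=0$ there are no guesses and $R/m=d$, which gives (a). With
$M_1=M_2=M/2$ we have $R/m=d/2$, which gives (b).

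\medskip\noindent\textbf{Part (c).}
Take $M_1=0$, and drop steps 1 and 5 and the loop on $\mu$. We also let the
register grow with the depth. Put $R_j=M(1-2^{-j})$. A call at depth $j$ receives
a register $z\in\mathbb Z^{R_j}$. If its node is internal, it splits $b$ as
$(b_1,b_2,b_3)$, where $b_1$ has $R_j$ digits and $b_2,b_3$ have $M2^{-j-1}$
digits each. It creates a field $z'$ as long as $b_2$, initially zero, and uses
$(z,z')\in\mathbb Z^{R_{j+1}}$ as the register for its recursive calls. The steps
become:
\begin{enumerate}
\item[$2'$.] Record $\nu:=|z|^2$. Add $b_1$ to $z$ and copy $b_2$ into $z'$.
\item[$3'$.] Guess $b_1'$ and $b_3'$. Subtract $b_1'$ from $z$, abort unless
$|z|^2=\nu$, and subtract $b_1'$ again. Set $\acc:=g(b_1',z',b_3')$. Set
$z':=b_3'$ and erase the guesses.
\item[$4'$.] Add $b_1$ to $z$, and abort unless $|z|^2=\nu$. Compare $b_3$ with
$z'$ digit by digit, and abort if they differ. Erase $z'$ and return $\acc$.
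\end{enumerate}
By (\ref{e:par}) and induction, a run survives exactly when all its guesses are
right. The surviving run restores $z$, returns the right digit, and is thrifty.
The main program tests the digits of $v_1$ one at a time, keeping one flag.

Step $3'$ occurs only at depths $j\le h-2$. During it, $z$, $z'$ and the guesses
make up $R_j+M$ coordinates, each of size $O(D)$. At all other times the register
has at most $M$ coordinates. So the number of configurations is
$O(D^{M+R_{h-2}+5h})$, and $(M+R_{h-2})/m=2d-d2^{2-h}$.
\end{proof}

For $h\ge3$, Section 5.1 of \cite{CMWBS} proves by Ne\v{c}iporuk's method that
binary BPs for \bt\ need $\Omega(k^{2d}/\log k)$ states if deterministic, and
$\Omega(k^{3d/2})$ states if nondeterministic. Since $n=\Theta(k^d\log k)$ for
fixed $h$, we obtain matching exponents.

\begin{cor}[Tight exponents for all heights]\label{c:tight}
Fix $d\ge2$ and $h\ge3$. For both \ft\ and \bt, the minimum size of a binary BP
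is $n^{2+o(1)}$ in the deterministic case and $n^{3/2+o(1)}$ in the
nondeterministic case.
\end{cor}

\subsection{Thrifty lower bounds}

We now show that the exponent in Theorem~\ref{t:upper}(c) has the right limit as
$h$ grows, and that it must approach this limit exponentially fast.

\begin{theorem}\label{t:lower}
Fix $d\ge2$ and $h\ge17$, and let $r=\lfloor(h-4)/13\rfloor$. Every
nondeterministic thrifty BP solving \bt\ has $\Omega(k^{2d-d2^{-r}})$ states.
\end{theorem}

Fix such a BP and a tuple $\vec l\in[k]^d$. Let $\Gamma$ consist of the start
state, the accepting state, and all states that query $f_j(\vec l\,)$ for a node
$j$ of height $2$. We will prove
\begin{equation}\label{e:gamma}
 |\Gamma|=\Omega\bigl(k^{d(1-2^{-r})}\bigr),
\end{equation}
with a constant depending only on $d$ and $h$. Apart from the start and accepting
states, the sets $\Gamma$ for the $k^d$ choices of $\vec l$ are disjoint. So
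(\ref{e:gamma}) implies the theorem.

Let $V$ be the set of nodes with heights $2,\dots,h-1$. For $v\in[k]^V$ define an
input $I_v$ as follows. Every group of sibling leaves is labelled $\vec l$, the
function $f_j$ is constantly $v_j$ for $j\in V$, and $f_1$ is constantly $1$. Fix
an accepting computation $\mathcal C(v)$ on $I_v$.

Cut $\mathcal C(v)$ into \emph{phases} at its visits to $\Gamma$. A
\emph{segment} is a nonempty sequence of consecutive phases, so both its ends lie
in $\Gamma$. A segment \emph{reads} a node if one of its edges leaves a state
that queries that node. It \emph{names} a node $j\in V$ if it reads the parent of
$j$. By thriftiness, only the first edge of a phase can read a node of height $2$.

The whole of $\mathcal C(v)$ reads the root, since otherwise it would still accept
when $f_1$ is made constantly $2$. It also reads each node $j$ that it names,
since otherwise it would be a nonthrifty accepting computation after $v_j$ is
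changed. Hence it reads every node of $V$.

\begin{lemma}\label{l:paste}
Let $\sigma$ and $\sigma'$ be segments of $\mathcal C(v)$ and $\mathcal C(v')$
with the same first state and the same last state. If $v$ and $v'$ agree on all
nodes of $V$ that $\sigma'$ reads, then they agree on all nodes that $\sigma'$
names.
\end{lemma}

\begin{proof}
The tables are constant, so every edge of $\sigma'$ agrees with $I_v$. Replacing
$\sigma$ by $\sigma'$ in $\mathcal C(v)$ thus gives an accepting computation on
$I_v$. The queries of $\sigma'$ must then be thrifty for both $I_v$ and $I_{v'}$.
\end{proof}

Call $v$ \emph{exceptional} if some segment of $\mathcal C(v)$ names at least
$2d$ nodes that it does not read. Call a segment \emph{$\theta$-rich} if it reads
at least four distinct nodes of height $\theta$.

\begin{lemma}\label{l:split}
Suppose $v$ is not exceptional and $2\le\theta\le h-14$. Every
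$(\theta+13)$-rich segment of $\mathcal C(v)$ contains three consecutive segments
$P,N,Q$ with the following properties. Both $P$ and $Q$ are $\theta$-rich, and
there are $d$ nodes with heights in $(\theta,\theta+13]$ that are named by $N$
and not read by $PNQ$.
\end{lemma}

\begin{proof}
Suppose a segment reads $n_j$ distinct nodes of height $j$. As $v$ is not
exceptional, $n_{j-1}\ge dn_j-(2d-1)$ for $3\le j\le h-1$. Hence
$n_{j-1}-3\ge d(n_j-3)$, and so
\begin{equation}\label{e:grow}
 n_j\ge4\quad\Longrightarrow\quad n_{j-t}\ge3+2^t\qquad(0\le t\le j-2).
\end{equation}
A single phase has $n_2\le1$, so it is not $j$-rich for any $j\ge2$.

Let $\sigma$ be $(\theta+13)$-rich. By (\ref{e:grow}) it is $\theta$-rich. Cut it
into blocks $\sigma_1,\dots,\sigma_p$ by repeatedly removing the shortest
$\theta$-rich prefix, and attach any remainder to the last block. Each block is
$\theta$-rich and reads at most $3+3+3=9$ nodes of height $\theta$. Since
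$81<3+2^7$, (\ref{e:grow}) gives:
\begin{quote}
$(*)$ No run of at most nine consecutive blocks is $j$-rich for any
$j\ge\theta+7$.
\end{quote}
By (\ref{e:grow}), $\sigma$ reads at least seven nodes of height $\theta+11$. By
$(*)$, the first four blocks together read at most three of them, and the same
holds for the last four. So some node $x$ of height $\theta+11$ is read by a
block $\sigma_i$ with $5\le i\le p-4$.

For $0\le t\le4$ let $N_t=\sigma_{i-t}\cdots\sigma_{i+t}$. Let $Z_t$ be the set
of nodes read by $N_t$ that lie in the subtree of $x$ at distance at most $t$
from $x$. Thus $Z_0=\{x\}$. If for some $t\le3$ at least $d$ children of nodes in
$Z_t$ are not read by $N_{t+1}$, then we may take $N=N_t$, $P=\sigma_{i-t-1}$ and
$Q=\sigma_{i+t+1}$. Otherwise, for all $t\le3$,
\[
 |Z_{t+1}|\ge1+d|Z_t|-(d-1)\ge2|Z_t|.
\]
Then $Z_4$ has at least $16$ nodes, spread over the five heights
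$\theta+7,\dots,\theta+11$. Four of them have the same height, which contradicts
$(*)$ for $N_4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
We attach a label to each $v$. If $v$ is exceptional, its label is a set $U$ of
$2d$ nodes that some segment names but does not read.

If $v$ is not exceptional, put $\theta_j=h-2-13j$, so that $\theta_r\ge2$. The
segment $\sigma_\emptyset=\mathcal C(v)$ is $\theta_0$-rich, because there are
$d^2\ge4$ nodes of height $h-2$. We apply Lemma~\ref{l:split} recursively. For
each binary string $w$ of length $j<r$, it gives consecutive segments
$\sigma_{w0},N_w,\sigma_{w1}$ inside $\sigma_w$, of which the outer two are
$\theta_{j+1}$-rich. It also gives a set $U_w$ of $d$ nodes with heights in
$(\theta_{j+1},\theta_j]$ that are named by $N_w$ and not read by
$\sigma_{w0}N_w\sigma_{w1}$. The label of $v$ is the family $(U_w)_w$.

The number of possible labels is at most a constant $C=C(d,h)$. So there is a set
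$E$ of at least $k^{|V|}/C$ vectors $v$ with a common label.

\medskip\noindent\textbf{Case I: the label is a set $U$ of $2d$ nodes.}
By Lemma~\ref{l:paste}, a vector $v\in E$ is determined by its values outside $U$
and the two ends of its chosen segment. Hence $|E|\le|\Gamma|^2k^{|V|-2d}$. This
gives $|\Gamma|\ge k^d/\sqrt C$, which implies (\ref{e:gamma}).

\medskip\noindent\textbf{Case II: the label is a family $(U_w)_w$.}
Let $v$ be uniformly distributed on $E$, and let $H$ denote Shannon entropy. For
$W\subseteq V$ write $v_W$ for the values on $W$ and $v_{-W}$ for the values
outside $W$. Put $\eta=d\log k-\log C$. For each set $U$ of $d$ nodes,
\begin{equation}\label{e:eta}
 H(v_U\mid v_{-U})=H(v)-H(v_{-U})\ge\eta.
\end{equation}
For $u\in\{0,1\}^r$ let $q_u\in\Gamma$ be the first state of $\sigma_u$, which is
a function of $v$. Let $W_w$ be the union of the sets $U_{w'}$ over all proper
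prefixes $w'$ of $w$. The ranges of heights show that $W_w\cap U_w=\emptyset$.

\medskip\noindent\textbf{Claim.} For each $j\le r$ there is a string $w$ of
length $j$ such that every $u\in\{0,1\}^r$ extending $w$ satisfies
\[
 H(q_u\mid v_{-W_w})\ge(1-2^{-j})\eta.
\]

For $j=0$ this is trivial. Suppose it holds for $w$, of length $j<r$. Write
$W=W_w$, $U=U_w$ and $Y=v_{-(W\cup U)}$. Let $u$ extend $w0$ and let $u'$ extend
$w1$. Consider the segment from the beginning of $\sigma_u$ to the beginning of
$\sigma_{u'}$. It contains $N_w$, so it names every node of $U$. It lies inside
$\sigma_{w0}N_w\sigma_{w1}$, and inside the corresponding segment for each prefix
of $w$, so it reads no node of $W\cup U$. By Lemma~\ref{l:paste}, the triple
$(q_u,q_{u'},Y)$ determines $v_U$. Therefore
\begin{align*}
 H(q_u\mid Y)+H(q_{u'}\mid Y)
 &\ge H(q_u,q_{u'}\mid Y)\\
 &=H(v_U\mid Y)+H(q_u,q_{u'}\mid v_{-W})\\
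 &\ge\eta+(1-2^{-j})\eta\;=\;2(1-2^{-j-1})\eta.
\end{align*}
The last inequality uses (\ref{e:eta}), the fact that conditioning does not
increase entropy, and the induction hypothesis. This holds for all pairs $u,u'$.
So either every $u$ extending $w0$ has $H(q_u\mid Y)\ge(1-2^{-j-1})\eta$, or
every $u'$ extending $w1$ satisfies the same bound. Since
$W_{w0}=W_{w1}=W\cup U$, the Claim follows.

Taking $j=r$ gives $\log|\Gamma|\ge(1-2^{-r})\eta$, which is (\ref{e:gamma}).
\end{proof}

The \emph{Thrifty Hypothesis} of \cite{CMWBS} asserts that no $k$-way BP for \ft\
does better than the best thrifty one. For large heights its deterministic form
was refuted by Cook and Mertz. We can now refute the nondeterministic form, and
lower the height in the deterministic one to $5$.

\begin{cor}\label{c:TH}
The Thrifty Hypothesis fails, by a polynomial factor, for nondeterministic BPs
whenever $d\ge2$ and $h\ge30$. It fails for deterministic BPs whenever $d=2$ and
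$h\ge5$.
\end{cor}

\begin{proof}
Merging final states turns a thrifty BP for \ft\ into one for \bt. For $h\ge30$,
Theorem~\ref{t:lower} gives a thrifty lower bound of $\Omega(k^{7d/4})$, while
Theorem~\ref{t:upper}(b) gives $O(k^{3d/2+\varepsilon})$ states. For the second
statement, compare Theorem~\ref{t:upper}(a) with the lower bound of $k^h$ for
deterministic thrifty BPs solving $BT_2^h(k)$ \cite[Section 5.3]{CMWBS}.
\end{proof}

\section{Conclusion}

The conjecture of \cite{CMWBS} that tree evaluation lies outside $\mathbf{NL}$
remains open, but the room left for it is a factor of $\sqrt{\log\log n}$ in
space. By Corollary~\ref{c:RS}, a superpolynomial lower bound for
nondeterministic BPs, even for thrifty ones, would also rule out graphs with
polynomially many disjoint induced matchings of linear size. It would be
interesting to know whether a deterministic algorithm can match
Theorem~\ref{t:main}.

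Two lower bounds at height $4$ were proposed in \cite{CMWBS} as ways past the
limits of Ne\v{c}iporuk's method. They are $\Omega(k^{10})$ for deterministic BPs
solving $FT_4^4(k)$ and $\Omega(k^5)$ for nondeterministic BPs solving
$BT_3^4(k)$. Both are false, since Theorem~\ref{t:upper} gives
$O(k^{8+\varepsilon})$ and $O(k^{4.5+\varepsilon})$ states respectively. By
Corollary~\ref{c:tight}, no fixed height can pass those limits by a polynomial
factor.

Some smaller questions remain. For $k$-way BPs and $h\ge4$, the exponent lies
between $2d-1$ and $2d$ in the deterministic case, and between $(3d-1)/2$ and
$3d/2$ in the nondeterministic case. For nondeterministic thrifty BPs on binary
trees, fractional pebbling is optimal for $h\le4$ and is beaten for $h\ge6$. We
do not know what happens at height $5$.

\end{document}
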